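\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Pcal}{{\mathcal P}}
\newcommand{\Fcal}{{\mathcal F}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{Rigid ellipsoids in lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ellipsoid that avoids a lattice is rigid if it is determined by the
lattice points on its boundary. The rigid ellipsoids centered at the
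origin are Voronoi's perfect forms. We show that the number of perfect
forms in $n$ variables lies between $n^{(3/4-o(1))n^2}$ and
$n^{(5/4+o(1))n^2}$. This determines the order of growth of its logarithm,
for which the earlier lower bounds were at most linear in $n$. We obtain
the same bounds for the number of perfect Delaunay polytopes of dimension
at most $n$. The lower bounds come from showing that, in a random lattice,
a ball can be made rigid by a small deformation.
\end{abstract}

\maketitle

\section{Introduction}

A positive definite quadratic form $Q$ on $\R^n$ is {\em perfect} if no
nonzero quadratic form vanishes on all of the minimal vectors of $Q$ in
$\Z^n$. Geometrically, one dilates the ellipsoid $\{Q<\lambda\}$ until it
touches $\Z^n\setminus\{0\}$, and asks that the points touched determine it
among the ellipsoids centered at the origin. Up to scaling and the action of
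$GL_n(\Z)$, there are only finitely many perfect forms \cite{Voronoi}. We let
$p_n$ denote their number.

Perfect forms are basic objects in the geometry of numbers. Each local maximum
of the density of lattice sphere packings is perfect, and Voronoi's algorithm
finds the densest lattice by listing all perfect forms
\cite{Martinet} \cite{Schurmann}. They also index the top cells of a
decomposition that is used to study the cohomology of $GL_n(\Z)$ \cite{Soule}.
For $n=1,\ldots,9$, the values of $p_n$ are
\[ 1,~ 1,~ 1,~ 2,~ 3,~ 7,~ 33,~ 10916,~ 2237251040. \]
See \cite{DSV} and \cite{DvW} for the last two.

How fast does $p_n$ grow? Bacher \cite{Bacher} proved that
$n^{1-\epsilon}<\log p_n<n^{3+\epsilon}$ for large $n$, and van Woerden
\cite{vW} improved the upper bound to $O(n^2\log n)$. The best lower bound
for $\log p_n$ that we know of is linear in $n$ (see \cite{vW}).
We show that van Woerden's bound has the correct order.

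\begin{thm} \label{Perfect}
The number of perfect forms satisfies
\[ \tfrac34\, n^2\log n-O(n^2\log\log n)~ \leq~ \log p_n~ \leq~
   \tfrac54\, n^2\log n+O(n^2). \]
\end{thm}

We do not construct these forms. Instead we show that they lie close to most
points of the space of lattices, and then compare volumes. For a symmetric
matrix $B$, write $B[x]=x^TBx$ and $\|B\|^2=\tr B^2$.

\begin{thm} \label{Approximation}
There is a constant $C$ such that the following holds with probability
$1-O(n^{-1/2})$ for a random lattice $\Lambda\subset\R^n$ of covolume one.
There exists $B$ with $\tr B=0$ and $\|B\|\leq C\log n$ such that
$|x|^2+B[x]$ is a perfect form on $\Lambda$.
\end{thm}

One may also let the center of the ellipsoid move. Suppose that the interior
of an ellipsoid contains no point of $\Z^k$, and that its boundary is the only
quadric through the lattice points that it touches. The convex hull of these
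points is called a {\em perfect Delaunay polytope} \cite{Erdahl}
\cite{DezaLaurent}. Let $d_k$ be the number of such polytopes of dimension $k$
up to affine automorphisms of $\Z^k$. In low dimensions they are rare: only
four have dimension at most seven \cite{Dutour7}. Explicit infinite families
were found in \cite{DutourSeries} and \cite{EOR}, but we know of no earlier
determination of their rate of growth.

\begin{thm} \label{Delaunay}
We have
\[ \tfrac34\, n^2\log n-O(n^2\log\log n)\leq \log\sum_{k\leq n}d_k\leq
   \tfrac54\, n^2\log n+O(n^2\log\log n). \]
For some constant $C$, the lower bound also holds for the sum over
$n-C\log^2n\leq k\leq n$.
\end{thm}

Two related quantities can be estimated with little additional work. Let $e_n$
be the number of similarity classes of {\em extreme} lattices, the local maxima
of the packing density. Let $v_n$ be the largest volume of a Delaunay simplex of
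an $n$-dimensional lattice, normalized so that a simplex spanned by a lattice
basis has volume one. Lov\'asz showed that $v_n\leq 2^nn!/\binom{2n}{n}$
(see \cite{DezaLaurent}), and Santos, Sch\"urmann, and Vallentin \cite{SSV}
constructed simplices of large volume.

\begin{thm} \label{Extreme}
We have $\log e_n\geq\frac12n^2\log n-O(n^2)$, and hence $\log e_n$ has order
$n^2\log n$. Moreover, $\log v_n=\frac12 n\log n+O(n\log\log n)$.
\end{thm}

Our approach follows the one that Broughton and Judge \cite{BJ} took to
ellipses in a translation surface. They describe an ellipse by a quadratic form,
so that avoiding or meeting a cone point is a linear condition. The resulting
cells are compact convex sets whose extreme points are the rigid ellipses and
strips, and the shapes of these extreme points retain the geometry of the
surface. We replace the surface by an $n$-dimensional flat torus with one marked
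point. Starting from a ball, we pass to an extreme point by maximizing a linear
function. The shape of this extreme point then locates the torus in its
moduli space to high precision, and so there must be many extreme points. As in
\cite{BJ}, the extreme point may be a cylinder rather than an ellipsoid. This is
why Theorem \ref{Delaunay} involves a sum over dimensions.

For lattices, the linear point of view goes back to Voronoi \cite{Voronoi}
and, in the inhomogeneous case, to Erdahl \cite{Erdahl}. The idea of deforming an
ellipsoid in a random lattice until it has many contact points appears in
Klartag's work on sphere packing \cite{Klartag}, where the deformation is a
stochastic process. Our upper bounds adapt van Woerden's volume argument, and
the lower bounds in Theorem \ref{Extreme} use Rogers' method of averaging over
lattices of prime index \cite{Rogers47}.

We do not close the gap between the constants $3/4$ and $5/4$, and we do not
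prove a lower bound for $d_n$ in each individual dimension.

\vspace{.4cm}

\paragraph{{\bf Outline of paper}}
In \S\ref{SectionPrelim} we fix normalizations and state the results that we
quote. In \S\ref{SectionQuadratic} we produce rigid ellipsoids as extreme
points. In \S\ref{SectionRandom} we show that, in a random lattice, these
extreme points are nearly round. In \S\ref{SectionPerfect} we deduce
Theorems \ref{Approximation} and \ref{Perfect}.

In \S\ref{SectionCovariance} we bound the covariance of a measure carried by
the boundary of an empty ellipsoid. This replaces Minkowski's convex body
theorem, which is not available once the center moves. In
\S\ref{SectionDelaunay} we prove Theorem \ref{Delaunay}, and in
\S\ref{SectionOverlattices} we prove Theorem \ref{Extreme}.

\vspace{.4cm}

\paragraph{{\bf Notation}}
The letters $C$ and $c$ denote positive absolute constants, and $n$ is large
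whenever an estimate requires it. The remaining notation is listed below.

\vspace{.3cm}

\begin{tabular}{lll}
$\Sym_n$, $\Pcal_n$ & \S\ref{SectionPrelim} & symmetric and positive definite matrices \\
$N=N_n$ & \S\ref{SectionPrelim} & $n(n+1)/2$ \\
$T_n(\rho)$ & \S\ref{SectionPrelim} & truncated cone about the identity \\
$\Fcal_n$, $\Delta_n$ & \S\ref{SectionPrelim} & Minkowski's domain and its volume \\
$\Sigma_g$ & \S\ref{SectionPrelim} & $(g^Tg)^{-1}$ \\
$\theta_n$ & \S\ref{SectionPrelim} & $10(\log n+2)$ \\
$\Ecal_n$ & \S\ref{SectionQuadratic} & quadratic polynomials that are nonnegative on $\Z^n$ \\
$Z(q)$ & \S\ref{SectionQuadratic} & zeros of $q$ in $\Z^n$ \\
$r$, $R$ & \S\ref{SectionRandom} & radii of the balls of volume $1/n$ and $n^9$ \\
$\rho_n$ & \S\ref{SectionRandom} & a fixed multiple of $\log n$
\end{tabular}


\section{Preliminaries on lattices} \label{SectionPrelim}

Let $\Sym_n$ be the space of real symmetric $n\times n$ matrices. Its dimension
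is $N=N_n=n(n+1)/2$. We measure volume using the entries on and above the
diagonal as coordinates, so that the integral matrices form a lattice of
covolume one. The map $\Sigma\mapsto h\Sigma h^T$ multiplies volume by
$|\det h|^{n+1}$. If a set is not evidently measurable, then $\vol$ denotes its
outer measure. Define
\[ T_n(\rho)~ =~ \{t(I+B)~ |~ 0\leq t\leq1,~ B\in\Sym_n,~ \|B\|\leq\rho\}. \]

\begin{lem} \label{Tube}
If $\rho\geq1$, then $\vol T_n(\rho)\leq(C\rho/n)^N$.
\end{lem}

\begin{proof}
The set lies within distance $\rho$ of a segment of length $\sqrt n$. Hence it is
covered by at most $\sqrt n+2$ balls of radius $2\rho$. Each has volume at most
$(C\rho/\sqrt N)^N$.
\end{proof}

The group $GL_n(\Z)$ acts by $\Sigma\mapsto h\Sigma h^T$ on the cone $\Pcal_n$ of
positive definite matrices. Matrices in the same orbit will be called
{\em equivalent}. A finite subgroup of $GL_n(\Z)$ injects into $GL_n(\Z/3\Z)$,
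and so has order at most $3^{n^2}$.

\begin{thm}[Minkowski \cite{Minkowski}] \label{MinkowskiVolume}
The action has a fundamental domain $\Fcal_n$ that is a cone, and
\[ \Delta_n~ :=~ \vol\{\Sigma\in\Fcal_n~|~\det\Sigma\leq1\}~ =~
   \frac{2}{n+1}\prod_{j=2}^n\pi^{-j/2}\,\Gamma(j/2)\,\zeta(j). \]
\end{thm}

By Stirling's formula,
\begin{equation} \label{DeltaGrowth}
 \log\Delta_n~ =~ \tfrac14n^2\log n+O(n^2).
\end{equation}

A {\em random lattice} is $g\Z^n$, where $g$ is distributed according to the
invariant probability measure on $SL_n(\R)/SL_n(\Z)$. A {\em random grid} is
$g(\Z^n-m)$, where in addition $m$ is uniform in $\R^n/\Z^n$. In each case, set
$\Sigma_g=(g^Tg)^{-1}$. If $F\in\Sym_n$ and $Q=g^TFg$, then
\begin{equation} \label{Spectrum}
 Q\Sigma_g \mbox{ and } F \mbox{ have the same eigenvalues.}
\end{equation}

\begin{lem} \label{Probability}
Let $A\subset\Pcal_n$. Suppose that, on some event, $\Sigma_g$ is equivalent to
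a matrix $\Sigma$ such that $t\Sigma\in A$ for all $0<t\leq1$. Then the event has
probability at most $\vol(A)/\Delta_n$.
\end{lem}

\begin{proof}
Assign to each set $E$ of matrices of determinant one the volume of
$(0,1]\cdot E$. This measure is invariant under $SL_n(\R)$. By the uniqueness of
the invariant measure, its restriction to $\Fcal_n$, divided by $\Delta_n$, is the
law of the class of $\Sigma_g$. The part of $\Fcal_n$ that is equivalent to a point
of $A$ has volume at most $\vol(A)$.
\end{proof}

Let $\phi:\R^n\to\R$ be bounded and measurable with compact support. For a
lattice, let $S(\phi)$ be $\zeta(n)$ times the sum of $\phi$ over the primitive
vectors. For a grid, let $S(\phi)$ be the sum of $\phi$ over all of its points.

\begin{thm}[Siegel \cite{Siegel}, Rogers \cite{Rogers55}] \label{Moments}
Let $n\geq3$. For both the random lattice and the random grid, $S(\phi)$ has mean
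$\int\phi$ and variance at most $2\zeta(n)\int\phi^2$.
\end{thm}

The statement for grids follows from Siegel's formula alone. Indeed, the average
of $S(\phi)^2$ over $m$ is $\sum_{v\in g\Z^n}\int\phi(x)\phi(x+v)\,dx$, and the
terms with $v\neq0$ have total mean $(\int\phi)^2$.

We will use two further results.

\begin{thm}[Bourgain \cite{Bourgain}; see also \cite{CW}] \label{Hyper}
There is an absolute constant $C_0\geq1$ such that $\|f\|_8\leq C_0\|f\|_2$ for
each polynomial $f$ of degree at most two. Here the norms are taken with respect
to the uniform probability measure on any convex body in $\R^n$.
\end{thm}

\begin{thm}[Regev and Stephens-Davidowitz \cite{RSD}] \label{Reverse}
Let $\theta_n=10(\log n+2)$. If each sublattice of a lattice $L\subset\R^n$ has
covolume at least one in its span, then
$\sum_{y\in L}\exp(-\pi\theta_n^2|y|^2)\leq3/2$.
\end{thm}


\section{Quadratic polynomials and extreme points} \label{SectionQuadratic}

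By a {\em quadratic polynomial} we mean a real polynomial of degree at most two.
The matrix of its quadratic part will be denoted by the corresponding capital
letter. Let $\Ecal_n$ be the convex cone of quadratic polynomials that are
nonnegative on $\Z^n$, and let $Z(q)=\{x\in\Z^n~|~q(x)=0\}$. If $q\in\Ecal_n$, then
$Q$ is positive semidefinite.

\begin{defn}
A polynomial $q\in\Ecal_n$ is {\em rigid} if $Q$ is positive definite and each
quadratic polynomial that vanishes on $Z(q)$ is a multiple of $q$.
\end{defn}

Thus $d_n$ is the number of rigid polynomials up to positive scalars and affine
automorphisms of $\Z^n$.

\begin{lem} \label{Stability}
Let $q$ be a quadratic polynomial that is nonnegative on $A\subset\Z^n$, and
suppose that $Q$ is positive definite. If a quadratic polynomial $f$ is
nonnegative on $A\cap Z(q)$, then $q+\epsilon f$ is nonnegative on $A$ for all
small $\epsilon>0$.
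\end{lem}

\begin{proof}
On $A\setminus Z(q)$, the function $q(x)/(1+|x|^2)$ is bounded below by a positive
number, and $f(x)/(1+|x|^2)$ is bounded.
\end{proof}

The next two propositions are due to Voronoi and Erdahl respectively. We include
the short proofs.

\begin{prop} \label{VoronoiLP}
Let $\Sigma\in\Pcal_n$. Among the quadratic forms $Q$ with $Q\geq1$ on
$\Z^n\setminus\{0\}$, the minimum of $\tr(Q\Sigma)$ is attained by a perfect form
whose minimum is one.
\end{prop}

\begin{proof}
Each such form is semidefinite. It is definite because $\{Q<1\}$ has finite volume
by Minkowski's convex body theorem. The sublevel sets of $\tr(Q\Sigma)$ are
therefore compact. Let $Q$ be an extreme point of the set of minimizers. If a form
$B$ vanishes on $Z(Q-1)$, then by Lemma \ref{Stability} both $Q\pm\epsilon B$
satisfy the constraints. Both are then minimizers, and so $B=0$.
\end{proof}

\begin{prop} \label{ExtremeRay}
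Suppose that $q$ spans an extreme ray of $\Ecal_n$ and takes a negative value on
$\R^n$. Then $q=\bar q\circ\pi$, where $\pi:\Z^n\to\Z^k$ is a surjective
homomorphism and $\bar q\in\Ecal_k$ is rigid.
\end{prop}

\begin{proof}
Let $K$ be the kernel of $Q$. The linear part of $q$ vanishes on $K$. Otherwise $q$
would tend to $-\infty$ along the lattice points nearest to some ray in $K$. Hence
$q$ is invariant under $K$ and is bounded below.

Let $H$ be the closure of $\Z^n+K$, and let $W\supset K$ be the identity component
of $H$. The image of $\Z^n$ in $\R^n/W$ is a lattice, and $q\geq0$ on $H$. Define
\[ q_1(x)~ =~ \min_{w\in W}q(x+w). \]
Then $q_1$ and $q-q_1$ both belong to $\Ecal_n$, and $q_1\neq0$ because it takes a
negative value. Thus $q$ is a multiple of $q_1$, and $W=K$.

It follows that $q$ descends to a polynomial $\bar q$ on $\R^n/K$ with definite
quadratic part, and $\bar q$ spans an extreme ray of $\Ecal_k$. If $f$ vanishes on
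$Z(\bar q)$, then $\bar q\pm\epsilon f\in\Ecal_k$ by Lemma \ref{Stability}.
Therefore $f$ is a multiple of $\bar q$.
\end{proof}

If a probability measure has mean $m$ and covariance matrix $\Sigma$, then the
integral of a quadratic polynomial $f$ equals
\begin{equation} \label{Expectation}
 f(m)+\tr(F\Sigma).
\end{equation}

\begin{prop} \label{ErdahlLP}
Let $m\in\R^n$ and $\Sigma\in\Pcal_n$, and suppose that
\[ \lambda~ :=~ \sup\{-q(m)~|~q\in\Ecal_n,~\tr(Q\Sigma)=n\} \]
is positive. Then the supremum is attained by some $q=\bar q\circ\pi$ as in
Proposition \ref{ExtremeRay}. Moreover, $(\lambda/n)\,\pi\Sigma\pi^T$ is the
covariance of a probability measure on $Z(\bar q)$.
\end{prop}

\begin{proof}
The set of competitors with $q(m)\leq0$ is compact. Indeed, $Q$ is bounded, and one
bounds the remaining coefficients by evaluating $q$ at finitely many lattice points
whose convex hull contains $m$ in its interior.

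Let $q$ be an extreme point of the set of maximizers, and suppose that
$q=q_1+q_2$ with $q_i\in\Ecal_n$. If $Q_i=0$, then $q_i$ is a nonnegative constant,
and this constant is zero by maximality. If $Q_1$ and $Q_2$ are both nonzero, then
$q$ is a convex combination of multiples of $q_1$ and $q_2$ that are competitors.
These multiples are maximizers, and so they equal $q$. Hence $q$ spans an extreme
ray, and Proposition \ref{ExtremeRay} applies.

For a quadratic polynomial $f$ on $\R^k$, set
\[ \Phi(f)~ =~ f(\pi m)+\frac{\lambda}{n}\tr(F\,\pi\Sigma\pi^T). \]
By the definition of $\lambda$, we have $\Phi\geq0$ on $\Ecal_k$ and
$\Phi(\bar q)=0$. By Lemma \ref{Stability}, $\Phi(f)\geq0$ whenever $f\geq0$ on the
finite set $Z(\bar q)$. Farkas' lemma then shows that $\Phi$ is integration against
a positive measure on $Z(\bar q)$. Since $\Phi(1)=1$, this is a probability
measure, and comparison with (\ref{Expectation}) identifies its covariance.
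\end{proof}


\section{Ellipsoids in a random lattice} \label{SectionRandom}

Let $r$ and $R$ be the radii of the balls in $\R^n$ of volume $1/n$ and $n^9$. Then
\begin{equation} \label{Radii}
 r^2~\geq~\frac n{20} \qquad\mbox{and}\qquad
 1-\frac{r^2}{R^2}~=~1-n^{-20/n}~\leq~\frac{20\log n}{n}.
\end{equation}
Let $D$ be the ball of radius $R$ centered at the origin. In this section, means
and norms of polynomials refer to the uniform probability measure on $D$. Set
$c_0=1/(20C_0^2)$, where $C_0$ is the constant in Theorem \ref{Hyper}.

\begin{defn} \label{Good}
A lattice or grid $\Lambda$ is {\em balanced} if the following hold.
\begin{enumerate}
\item Each point of $\Lambda$, other than the origin in the case of a lattice, has
norm at least $r$.
\item For each quadratic polynomial $f$ with mean zero, there exists a nonzero
$x\in\Lambda\cap D$ such that $f(x)\leq-c_0\|f\|_2$.
\end{enumerate}
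\end{defn}

The point of (2) is that it holds for all $f$ at once. We may therefore apply it to
a polynomial that depends on $\Lambda$.

\begin{prop} \label{Balanced}
The random lattice and the random grid are each balanced with probability
$1-O(n^{-1/2})$.
\end{prop}

\begin{proof}
By Theorem \ref{Moments}, condition (1) fails with probability at most $1/n$.

For a polynomial $\phi$, let $\Av(\phi)=n^{-9}S(\phi\cdot1_D)$, and let $\bar\phi$ be
the mean of $\phi$. By Theorem \ref{Moments}, the expectation of
$(\Av(\phi)-\bar\phi)^2$ is at most $4n^{-9}\|\phi\|_2^2$. The space of polynomials
of degree at most eight has dimension at most $n^8$. Sum the last estimate over an
orthonormal basis of this space and apply Markov's inequality. We find that, with
probability at least $1-4n^{-1/2}$,
\begin{equation} \label{Design}
 |\Av(\phi)-\bar\phi|~\leq~n^{-1/4}\|\phi\|_2
 \quad\mbox{ for every }\phi\mbox{ of degree at most eight.}
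\end{equation}

Suppose that (\ref{Design}) holds, and let $f$ be a quadratic polynomial with
$\bar f=0$ and $\|f\|_2=1$. By Theorem \ref{Hyper}, both $\|f^2\|_2$ and $\|f^4\|_2$
are at most $C_0^4$. Thus, for large $n$,
\[ \Av(1)\leq2,\qquad |\Av(f)|\leq n^{-1/4},\qquad \Av(f^2)\geq\tfrac12,\qquad
   \Av(f^4)\leq2C_0^4. \]
The functional $\Av$ is integration against a positive measure on the nonzero
points of $\Lambda\cap D$. H\"older's inequality gives
$\Av(f^2)\leq\Av(|f|)^{2/3}\Av(f^4)^{1/3}$, and so $\Av(|f|)\geq1/(4C_0^2)$. The
negative part $f^-=(|f|-f)/2$ therefore satisfies $\Av(f^-)\geq1/(10C_0^2)$. Since
$\Av(1)\leq2$, we have $f^-(x)\geq c_0$ at some point $x$ in the support.
\end{proof}

Set $\rho_n=(20/c_0)\log n$.

\begin{prop} \label{Confinement}
Let $\Lambda$ be balanced. Suppose that $\tr B=0$, that $\lambda\geq r^2$, and that
\[ |x|^2+B[x]+2b\cdot x~\geq~\lambda \]
for each nonzero $x\in\Lambda$. Then $\|B\|\leq\rho_n$.
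\end{prop}

\begin{proof}
The polynomial $f(x)=B[x]+2b\cdot x$ has mean zero. Its even and odd parts are
orthogonal, and so
\[ \|f\|_2^2~\geq~\frac1{\vol D}\int_DB[x]^2\,dx~=~\frac{2R^4\|B\|^2}{(n+2)(n+4)}
   ~\geq~\frac{R^4\|B\|^2}{n^2}. \]
At the point $x$ provided by Definition \ref{Good}, we have
\[ r^2~\leq~|x|^2+f(x)~\leq~R^2\left(1-c_0\frac{\|B\|}{n}\right). \]
The claim follows from (\ref{Radii}).
\end{proof}


\section{The number of perfect forms} \label{SectionPerfect}

By Proposition \ref{Balanced}, the following implies Theorem \ref{Approximation}.

\begin{prop} \label{NearPerfect}
If the lattice $\Lambda=g\Z^n$ is balanced, then there exists $B$ with $\tr B=0$,
$\|B\|\leq\rho_n$, and $\det(I+B)\geq5^{-n}$ such that $g^T(I+B)g$ is perfect.
\end{prop}

\begin{proof}
Let $Q$ be the perfect form that Proposition \ref{VoronoiLP} associates to
$\Sigma_g$. Write $Q=\lambda^{-1}g^T(I+B)g$ with $\tr B=0$. By (\ref{Spectrum}), we
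have $\tr(Q\Sigma_g)=n/\lambda$. Since $\Lambda$ is balanced, the form $r^{-2}g^Tg$
is a competitor, and hence $\lambda\geq r^2$. Proposition \ref{Confinement} gives
$\|B\|\leq\rho_n$.

The ellipsoid $\{x~|~(I+B)[x]<\lambda\}$ contains no nonzero point of $\Lambda$. Its
volume is at least $n^{-1}\det(I+B)^{-1/2}$, and is at most $2^n$ by Minkowski's
convex body theorem. Thus $\det(I+B)\geq n^{-2}4^{-n}\geq5^{-n}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{Perfect}]
Fix a perfect form $Q_0$ with $\det Q_0=1$. Consider the event that the random
lattice is balanced and that some form given by Proposition \ref{NearPerfect}
belongs to the class of $Q_0$. After a change of basis of $\Z^n$, we have
$g^T(I+B)g=sQ_0$, where $s=\det(I+B)^{1/n}\geq1/5$. By (\ref{Spectrum}),
\[ Q_0^{1/2}\,\Sigma_g\,Q_0^{1/2}~=~s^{-1}(I+B') \]
for some $B'$ with $\|B'\|\leq\rho_n$. Thus, for $0<t\leq1$, the matrix $t\Sigma_g$
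lies in $5\,Q_0^{-1/2}\,T_n(\rho_n)\,Q_0^{-1/2}$. By Lemmas \ref{Tube} and
\ref{Probability}, the event has probability at most $(C\rho_n/n)^N/\Delta_n$.

As $Q_0$ ranges over the $p_n$ classes, these events cover a set of probability at
least $1/2$. Therefore
\[ p_n~\geq~\frac{\Delta_n}2\left(\frac n{C\rho_n}\right)^N. \]
By (\ref{DeltaGrowth}), the logarithm of the right hand side equals
$(\frac14+\frac12)n^2\log n-O(n^2\log\log n)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{Perfect}]
Let $Q$ be a perfect form with minimum one. Choose minimal vectors
$x_1,\ldots,x_N$ such that the matrices $x_ix_i^T$ are linearly independent. Let
$V(Q)$ be the cone spanned by the matrices $xx^T$, where $x$ ranges over all of the
minimal vectors. It contains the simplex
\[ \left\{\textstyle\sum_it_ix_ix_i^T~\big|~t_i\geq0,~\sum_it_i\leq1\right\}. \]
This simplex has integral vertices, and so its volume is at least $1/N!$. Each
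$\Sigma$ in the simplex satisfies $\tr(Q\Sigma)\leq1$, and hence
$\det(Q\Sigma)\leq n^{-n}$. Minkowski's convex body theorem gives
$\det Q\geq n^{-n}$, and therefore $\det\Sigma\leq1$.

Let $Q'\neq Q$ be another perfect form with minimum one. On $V(Q)$ we have
$\tr(Q\Sigma)\leq\tr(Q'\Sigma)$, and on $V(Q')$ we have the opposite inequality.
Thus $V(Q)\cap V(Q')$ lies in a hyperplane. It follows that, up to null sets, the
cones associated to different classes have disjoint images in $\Fcal_n$, and each
cone maps to its image with multiplicity at most $3^{n^2}$. Hence
\[ p_n~\leq~3^{n^2}\,N!\,\Delta_n. \]
Since $\log N!=n^2\log n+O(n^2)$, the claim follows from (\ref{DeltaGrowth}).
\end{proof}


\section{Covariances on empty ellipsoids} \label{SectionCovariance}

An empty ellipsoid that is not centered at a lattice point can have arbitrarily
large volume. We show here that the lattice points on its boundary are nonetheless
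constrained. The first lemma is a standard computation with discrete Gaussians.
Compare \cite{Banaszczyk} and \cite{MR}.

\begin{lem} \label{Gaussian}
Let $L$ be a lattice in a Euclidean space $W$ whose dual satisfies
$\sum_{y\in L^*}e^{-\pi|y|^2}\leq3/2$. For all $a,m\in W$, there exists a
probability measure on $a+L$ with mean $m$ and covariance at most $\frac45I$.
\end{lem}

\begin{proof}
For $z\in W$, give each $x\in a+L$ a weight proportional to $e^{-\pi|x-z|^2/2}$. By
Poisson summation, the sum of these exponentials is a constant multiple of
\[ h(z)~=~\sum_{y\in L^*}e^{-2\pi|y|^2}\cos(2\pi y\cdot(z-a))~\geq~\frac12. \]
Differentiating, we find that the mean and covariance of the measure are
\[ z+\frac1\pi\nabla\log h(z)\qquad\mbox{and}\qquad
   \frac1\pi I+\frac1{\pi^2}\Hess\log h(z). \]
The mean is a continuous function of $z$ that differs from $z$ by a bounded amount.
Hence it takes the value $m$. Since $|y|^2e^{-\pi|y|^2}\leq1/(\pi e)$, we have
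\[ \Hess\log h~\leq~\frac{\Hess h}{h}~\leq~
   8\pi^2\sum_{y\neq0}|y|^2e^{-2\pi|y|^2}\,I~\leq~\frac{4\pi}{e}\,I. \]
Finally, $(1+4/e)/\pi<4/5$.
\end{proof}

\begin{prop} \label{Covariance}
Let $q\in\Ecal_k$ have a positive definite quadratic part. If $\Sigma$ is the
covariance of a probability measure on $Z(q)$, then $\det\Sigma\leq\theta_k^{2k}$.
\end{prop}

\begin{proof}
Suppose not. Change coordinates linearly so that $\Sigma=I$. Then $\Z^k$ becomes a
lattice $\Lambda$ with $\theta_k^k\covol(\Lambda)<1$. Choose a primitive sublattice
$L$ that minimizes $\theta_k^{{\rm rank}\,L}\covol(L)$. The zero sublattice has
value one, and so $L$ has rank $j\geq1$. Let $W$ be its span.

If $M$ is a primitive sublattice of $L^*$ of rank $i$, then $L\cap M^\perp$ has rank
$j-i$ and covolume $\covol(L)\covol(M)$. By the choice of $L$, we have
$\covol(M)\geq\theta_k^i$. Thus Theorem \ref{Reverse} applies to
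$\theta_k^{-1}L^*$. Since $\theta_j\leq\theta_k$, the lattice $L$ satisfies the
hypothesis of Lemma \ref{Gaussian}.

Let $x$ be a random point with the given law, and let $m$ be its mean. We define a
new random point $x'\in\Lambda$. Its component in $W^\perp$ is that of $x$. Given
this component, the possible components in $W$ form a coset of $L$. We choose one
of them according to Lemma \ref{Gaussian}, with mean equal to the component of $m$
in $W$.

Then $x'$ has mean $m$. Its covariance $\Sigma'$ is block diagonal, equal to $I$ on
$W^\perp$ and at most $\frac45I$ on $W$. By (\ref{Expectation}), the expectation of
$q(x')$ is
\[ q(m)+\tr(Q\Sigma')~<~q(m)+\tr(Q\Sigma)~=~0. \]
This is impossible because $q\geq0$ on $\Lambda$.
\end{proof}

We will say that a semidefinite matrix $Q$ is {\em $\rho$-round} with respect to a
semidefinite matrix $\Sigma$ if there exists $s>0$ such that
\begin{equation} \label{Round}
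 \|s^{-1}Q^{1/2}\Sigma Q^{1/2}-I\|~\leq~\rho.
\end{equation}
This condition depends only on the eigenvalues of $Q\Sigma$. It allows as many as
$\rho^2$ of them to be very small. Proposition \ref{Covariance} lets us control
the corresponding directions.

\begin{prop} \label{RoundVolume}
Let $n-\rho_n^2\leq k\leq n$, and let $q\in\Ecal_k$ be rigid. Let $G$ be the set of
covariances of probability measures on $Z(q)$ with respect to which $Q$ is
$\rho_n$-round. Then
\[ \log\vol\big((0,1]\cdot G\big)~\leq~-\tfrac12n^2\log n+O(n^2\log\log n). \]
\end{prop}

\begin{proof}
Write $\rho=\rho_n$, and assume that $G\neq\emptyset$. Let $K$ be the convex hull of
all covariances of probability measures on $Z(q)$. An average of covariances is at
most the covariance of the averaged measure. Hence $\det\leq\theta_k^{2k}$ on $K$ by
Proposition \ref{Covariance}. Since $Z(q)$ affinely spans $\R^k$, the compact set $K$
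contains a definite matrix.

Change coordinates so that the maximum of $\det$ on $K$ is attained at $I$, and so
that $Q$ is diagonal with entries $\mu_1,\ldots,\mu_k$. Volumes in the original
coordinates are at most $\theta_k^{k(k+1)}$ times volumes in the new ones.
Differentiating $\det$ along segments that start at $I$, we find that
$\tr\Sigma\leq k$ on $K$. In particular, all entries of matrices in $K$ lie in
$[-k,k]$.

If (\ref{Round}) holds, then $\mu_a\Sigma_{aa}\geq s/2$ for all but at most $4\rho^2$
indices $a$. It follows that the values of $s$ that occur for $\Sigma\in G$ have a
finite supremum $s_*$. Choose $\Sigma^0\in G$ for which (\ref{Round}) holds with some
$s\geq s_*/2$, and let
\[ J~=~\{a~|~\mu_a\Sigma^0_{aa}\geq s_*/4\}. \]
The cardinality $l$ of $J$ satisfies $l\geq k-4\rho^2\geq k/2$. We have
$\sum_{a\in J}s_*/\mu_a\leq4\tr\Sigma^0\leq8l$, and therefore
$\prod_{a\in J}s_*/\mu_a\leq8^l$.

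Let $E$ be the diagonal matrix with entries $(s_*/\mu_a)^{1/2}$ for $a\in J$. By
(\ref{Round}), the $J\times J$ block of each matrix in $(0,1]\cdot G$ lies in
$E\,T_l(\rho)\,E$. By Lemma \ref{Tube}, this set has volume at most
$(8C\rho/l)^{N_l}$. There are at most $4\rho^2k$ other entries on or above the
diagonal. In sum,
\[ \vol\big((0,1]\cdot G\big)~\leq~\theta_k^{k(k+1)}
   \left(\frac{8C\rho}{l}\right)^{N_l}(2k)^{4\rho^2k}. \]
The claim follows because $l=n-O(\log^2n)$, and both $\rho$ and $\theta_k$ are
$O(\log n)$.
\end{proof}


\section{The number of perfect Delaunay polytopes} \label{SectionDelaunay}

We first record the analogue of Proposition \ref{NearPerfect}.

\begin{prop} \label{NearRigid}
Suppose that the grid $g(\Z^n-m)$ is balanced. Then there exist $k\geq n-\rho_n^2$, a
surjective homomorphism $\pi:\Z^n\to\Z^k$, and a rigid $\bar q\in\Ecal_k$ such that
\[ \pi\Sigma_g\pi^T~\in~(0,20]\cdot G, \]
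where $G$ is the set associated to $\bar q$ in Proposition \ref{RoundVolume}.
\end{prop}

\begin{proof}
Apply Proposition \ref{ErdahlLP} to $m$ and $\Sigma_g$. The polynomial
$z\mapsto|g(z-m)|^2-r^2$ is a competitor, and so $\lambda\geq r^2\geq n/20$. In the
variable $x=g(z-m)$, the maximizer $q=\bar q\circ\pi$ has the form
\[ |x|^2+B[x]+2b\cdot x-\lambda \]
with $\tr B=0$. By Proposition \ref{Confinement}, we have $\|B\|\leq\rho_n$.

Let $\bar\Sigma=\pi\Sigma_g\pi^T$. By (\ref{Spectrum}), the eigenvalues of $I+B$ are
those of $Q\Sigma_g$. These consist of the eigenvalues of $\bar Q\bar\Sigma$ together
with $n-k$ zeros. Hence $n-k\leq\rho_n^2$, and $\bar Q$ is $\rho_n$-round with respect
to each positive multiple of $\bar\Sigma$. By Proposition \ref{ErdahlLP}, the matrix
$(\lambda/n)\bar\Sigma$ belongs to $G$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{Delaunay}]
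Fix a rigid $\bar q\in\Ecal_k$ with $j:=n-k\leq\rho_n^2$, and let $G'=(0,20]\cdot G$.
We estimate the probability that the conclusion of Proposition \ref{NearRigid} holds
with a polynomial in the class of $\bar q$. Since translating or scaling $\bar q$
does not change $G$, on this event $\Sigma_g$ is equivalent to a matrix whose upper
left $k\times k$ block lies in $G'$.

If $j=0$, then by Lemma \ref{Probability} the probability is at most
$\vol(G')/\Delta_n$. If $j\geq1$, then write each $\Sigma\in\Pcal_n$ as
\[ \Sigma~=~\left(\begin{array}{cc}\bar\Sigma&\bar\Sigma U^T\\
      U\bar\Sigma&U\bar\Sigma U^T+\Sigma'\end{array}\right) \]
with $\bar\Sigma\in\Pcal_k$, $\Sigma'\in\Pcal_j$, and $U$ a $j\times k$ matrix. We have
\[ \det\Sigma=\det\bar\Sigma\cdot\det\Sigma'\qquad\mbox{and}\qquad
   d\Sigma=(\det\bar\Sigma)^j\,d\bar\Sigma\,dU\,d\Sigma'. \]
Using the elements of $GL_n(\Z)$ that preserve the first $k$ coordinates, we may
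arrange that $\Sigma'\in\Fcal_j$ and that the entries of $U$ lie in $[0,1]$. This does
not change $\bar\Sigma$.

Let $A$ be the set of such $\Sigma$ with $\bar\Sigma\in G'$ and $\det\Sigma\leq1$. It is
preserved under multiplication by each $t\in(0,1]$. For fixed $\bar\Sigma$, the
possible $\Sigma'$ form a set of volume $\Delta_j(\det\bar\Sigma)^{-(j+1)/2}$.
Therefore, by Proposition \ref{Covariance},
\[ \vol(A)~\leq~\Delta_j\int_{G'}(\det\bar\Sigma)^{(j-1)/2}\,d\bar\Sigma
   ~\leq~\Delta_j\,(20\,\theta_k^2)^{kj/2}\vol(G'). \]
Since $j=O(\log^2n)$, the factor that multiplies $\vol(G')$ is at most
$\exp(O(n\log^3n))$.

In each case, Lemma \ref{Probability}, Proposition \ref{RoundVolume}, and
(\ref{DeltaGrowth}) show that the probability is at most
\[ \exp\left(-\tfrac34n^2\log n+O(n^2\log\log n)\right). \]
The random grid is balanced with probability at least $1/2$. Hence the number of
classes with $n-\rho_n^2\leq k\leq n$ is at least half of the reciprocal of this bound.
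\end{proof}

We now turn to the upper bound. For a rigid $q\in\Ecal_n$, let
$\Omega_q\subset\R^n\times\Sym_n$ be the set of pairs $(m,t\Sigma)$ such that
$0<t\leq1$, and $m$ and $\Sigma$ are the mean and covariance of a probability measure
on $Z(q)$. Set $M=n+N$.

\begin{lem} \label{OmegaVolume}
We have $\vol(\Omega_q)\geq1/(N\cdot(M+1)!)$.
\end{lem}

\begin{proof}
The space of quadratic polynomials has dimension $M+1$. Since $q$ is rigid, there exist
$x_1,\ldots,x_M\in Z(q)$ such that the points $(x_i,x_ix_i^T)$ are the vertices of a
simplex $\sigma$ of dimension $M-1$. The point of $\sigma$ with barycentric coordinates
$w_i$ is $(m,\Sigma+mm^T)$, where $m$ and $\Sigma$ are the mean and covariance of the
measure $\sum_iw_i\delta_{x_i}$.

Let $u=x_1-x_2$. The vector $(0,uu^T)$ is integral, and it is transverse to $\sigma$
because $Q[u]>0$. Hence the prism $\Pi=\sigma+[0,1]\cdot(0,uu^T)$ has volume at least
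$1/(M-1)!$.

Apply the volume preserving map $(m,S)\mapsto(m,S-mm^T)$, and slice according to the
value of $m$. By (\ref{Expectation}), the slice of $\sigma$ lies in the hyperplane
$\tr(Q\Sigma)=-q(m)$. The cone over this slice with apex $0$ lies in $\Omega_q$, apart
from its apex. Its volume is $-q(m)/(N\,Q[u])$ times that of the slice of $\Pi$. Moreover,
\[ -q(m)~=~\tr(Q\Sigma)~=~\sum_{i<i'}w_iw_{i'}\,Q[x_i-x_{i'}]~\geq~w_1w_2\,Q[u]. \]
The average of $w_1w_2$ over $\sigma$ is $1/(M(M+1))$. The claim follows by integrating
over $m$.
\end{proof}

\begin{lem} \label{OmegaDisjoint}
If the rigid polynomials $q$ and $q'$ are not proportional, then
$\Omega_q\cap\Omega_{q'}$ has measure zero.
\end{lem}

\begin{proof}
Let $(m,\Sigma)$ belong to the intersection, with $\Sigma\neq0$. There exist $a,a'>0$
such that $(m,a\Sigma)$ and $(m,a'\Sigma)$ are the moments of measures on $Z(q)$ and
$Z(q')$ respectively. By (\ref{Expectation}),
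\[ q(m)+a\tr(Q\Sigma)~=~0~\leq~q(m)+a'\tr(Q\Sigma). \]
Thus $a\leq a'$, and by symmetry $a=a'$. It follows that $(m,a\Sigma+mm^T)$ satisfies two
distinct affine equations, one determined by $q$ and one by $q'$. Hence the points
in question lie in a smooth image of a manifold of dimension at most $M-1$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{Delaunay}]
Multiply the second coordinate of each $\Omega_q$ by $\theta_n^{-2}$. By Proposition
\ref{Covariance}, the resulting set lies, up to a null set, in
\[ \R^n\times\{\Sigma\in\Pcal_n~|~\det\Sigma\leq1\}. \]
The group of affine automorphisms of $\Z^n$ acts on this space. It preserves volume and
permutes the rescaled sets. Each orbit meets $[0,1]^n\times\Fcal_n$, and so the quotient
has volume at most $\Delta_n$. The stabilizer of $q$ is finite and contains no nontrivial
translation, and hence it has order at most $3^{n^2}$. By Lemmas \ref{OmegaVolume} and
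\ref{OmegaDisjoint},
\[ d_n~\leq~3^{n^2}\,\theta_n^{2N}\,N\,(M+1)!\;\Delta_n. \]
The logarithm of the right hand side is $\frac54n^2\log n+O(n^2\log\log n)$. Summing over
the dimensions $k\leq n$ does not change this estimate.
\end{proof}


\section{Overlattices of $A_n$} \label{SectionOverlattices}

In this section we prove Theorem \ref{Extreme}. Let $A_n$ be the lattice of integral
vectors in $\R^{n+1}$ whose coordinates sum to zero, regarded as a lattice in its span.
Its covolume is $\sqrt{n+1}$, and its covering radius is less than $n$. Its minimal
vectors have norm $\sqrt2$ and generate it, and its automorphism group has order
$2(n+1)!$.

\begin{lem} \label{Overlattice}
Let $K$ be a closed ball whose radius lies in $[1/2,2]$. There exists a prime $\ell$ with
$\log\ell=\frac12n\log n+O(n)$ such that at least $\ell^{n-1}/2$ lattices $L$ contain $A_n$
with index $\ell$ and satisfy $L\cap K=A_n\cap K$.
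\end{lem}

\begin{proof}
By Bertrand's postulate, there exists a prime $\ell$ with
\[ \frac1{16}~\leq~\frac{\ell\,\vol(K)}{\sqrt{n+1}}~\leq~\frac18. \]
Stirling's formula gives the estimate for $\log\ell$. There are
$(\ell^n-1)/(\ell-1)\geq\ell^{n-1}$ lattices that contain $A_n$ with index $\ell$. Each lies
in $\ell^{-1}A_n$, and each point of $\ell^{-1}A_n\setminus A_n$ belongs to exactly one of
them.

The Voronoi cells of the points of $\ell^{-1}A_n\cap K$ lie within distance $n/\ell$ of $K$.
This neighborhood of $K$ has volume at most $2\vol(K)$. Hence the number of these points is
at most $2\ell^n\vol(K)/\sqrt{n+1}\leq\ell^{n-1}/4$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Extreme}]
Let $K$ be the ball of radius $\sqrt2$ centered at the origin. Each lattice $L$ given by
Lemma \ref{Overlattice} has the same minimal vectors as $A_n$. By Voronoi's theorem
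\cite{Voronoi}, a lattice is extreme if and only if it is perfect and eutactic. Both
conditions depend only on the set of minimal vectors, and $A_n$ is extreme
\cite{Martinet}. Hence $L$ is extreme. A similarity between two such lattices permutes the
minimal vectors, and so is an automorphism of $A_n$. Therefore
\[ e_n~\geq~\frac{\ell^{n-1}}{4\,(n+1)!}, \]
which is the desired lower bound. Since $e_n\leq p_n$, the order of $\log e_n$ now follows
from Theorem \ref{Perfect}.

Next, let $\epsilon_0,\ldots,\epsilon_n$ be the standard basis of $\R^{n+1}$. The points
$\epsilon_i-\epsilon_0$ are the vertices of a regular simplex of normalized volume one in
$A_n$. Its circumscribed ball $K$ has radius $(n/(n+1))^{1/2}$ and contains no other point of
$A_n$. In each lattice given by Lemma \ref{Overlattice}, this is a Delaunay simplex of
normalized volume $\ell$. Hence $\log v_n\geq\frac12n\log n-O(n)$.

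Conversely, consider a Delaunay simplex of normalized volume $v$, and identify its lattice
with $\Z^n$. The uniform measure on its vertices has a covariance of determinant
$v^2/(n+1)^{n+1}$. By Proposition \ref{Covariance},
\[ v~\leq~(n+1)^{(n+1)/2}\,\theta_n^n. \qedhere \]
\end{proof}


\end{document}
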